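\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PN}{{\mathbb P}}
\newcommand{\KC}{{\mathbb C}}
\newcommand{\KR}{{\mathbb R}}
\newcommand{\KZ}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dist}{{\rm dist}}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Compact quotients of domains in projective space]{Compact quotients of complements of submanifolds in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
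The uniformization of compact complex manifolds by domains $\Omega = \PN_n \setminus E$ in projective space begins with the work of Schottky and Klein on Riemann surfaces. For $n = 2$ the compact quotients of such domains by groups of projective transformations are known (\cite{KO}, \cite{Kl}, \cite{CS}). From dimension three on the complement $E$ can be very small. In the classical examples $E \subset \PN_3$ is
\begin{enumerate}
 \item a line (Blanchard manifolds, \cite{Bl}),
 \item a pair of skew lines (manifolds of Hopf type) or
 \item a Cantor set of lines (Schottky manifolds, \cite{No}).
\end{enumerate}
The problem is to decide which $E$ occur. For algebraic $E$ of codimension at least two it is part of a problem raised by Claudon, H\"oring and Koll\'ar (\cite{CHK}, 1.6): classify the compact complex manifolds whose universal covering space is Zariski open in a compact complex manifold.

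In dimension three there are strong results of Kato. He decomposed quotients for which all components of $E$ are lines into manifolds of the first two kinds (\cite{Ka1}). He also determined the quotients of positive algebraic dimension of domains containing a line (\cite{Ka2}). In arbitrary dimension, L\'arusson showed that the quotients are never K\"ahler if $E \not= \emptyset$ has vanishing $(2n-2)$--dimensional Hausdorff measure (\cite{La}), and many examples have been constructed (\cite{No}, \cite{SV}, \cite{Ka3}). To our knowledge, however, it was not even known for which linear subspaces $E$ a compact quotient exists.

Here we solve the problem in every dimension when the components of $E$ are smooth. There may be uncountably many of them, and nothing is assumed about the algebraic dimension:

\begin{theorem} \label{main}
Let $M = \Omega/\Gamma$ be a compact quotient of a domain $\Omega = \PN_n \setminus E$ by a group $\Gamma \subset PGl_{n+1}(\KC)$, where $n \ge 2$ and $E \not= \emptyset$. Assume that every connected component of $E$ is a complex submanifold of $\PN_n$. Then $E$ is
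\begin{enumerate}
 \item a hyperplane,
 \item a linear subspace of codimension two, and $n$ is odd,
 \item the Segre variety $\PN_1 \times \PN_a \subset \PN_{2a+1}$,
 \item a smooth quadric in $\PN_7$,
 \item a union of two disjoint linear subspaces $\PN_k$ and $\PN_{n-k-1}$, or
 \item a set with infinitely many components, each of which is a linear $\PN_a$, and $n = 2a+1$.
\end{enumerate}
The group $\Gamma$ is virtually cyclic in case 5.). It is virtually free in case 6.), provided $n \ge 5$. Conversely, all six cases occur in all the dimensions listed.
\end{theorem}

The case of quadrics is a theorem of Kassel, Morita and Tholozan (\cite{KMT}), which we quote. Theorem~\ref{main} is proved in section~\ref{disc}, the examples are in section~\ref{Ex}. For the problem of \cite{CHK} it gives the answer when the compactification is $\PN_n$ and the boundary is smooth of codimension at least two:

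\begin{corollary} \label{zar}
Let $Z \subset \PN_n$ be a non--empty closed complex submanifold, all of whose components have codimension at least two. Then $\PN_n \setminus Z$ covers a compact complex manifold $M$ if and only if $Z$ is as in 2.), 3.) or 5.). In case 3.) a subgroup of finite index in $\pi_1(M)$ is isomorphic to a cocompact lattice in $PGl_2(\KC)$.
\end{corollary}

We do not treat singular $Z$, and in cases 1.), 2.) and 4.) we determine the domain but not all the groups. In odd dimensions the smoothness assumption can be replaced by a condition on the Hausdorff measure $\sH^n$ alone:

\begin{theorem} \label{thin}
Let $n = 2a+1 \ge 5$, and let $M$ be a compact complex manifold covered by $\PN_n \setminus E$, where $E$ is closed and $\sH^n(E) = 0$. Then $\pi_1(M)$ is virtually free, and every component of $E$ is a linear $\PN_a$.
\end{theorem}

This is sharp in two ways. For $n = 3$ the group $\KZ^4$ occurs. For every odd $n \ge 3$, surface groups occur with $\sH^n(E) < \infty$.

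Some words on the proof. The dynamics of $\Gamma$ show that $E$ is covered by large linear subspaces. If $E$ is connected and not linear, projective geometry does the rest. The main case is that of a linear subspace. Here $\Omega$ is the total space of $\sO(1)^{\oplus g}$ over some $\PN_r$, and we have to show that the base is at most a curve. If $\Gamma$ is a lattice of fiberwise translations, then $M$ is a family of tori, its Hodge bundle is trivial as a real bundle, and the first Pontryagin class gives $r \le 1$. In general $\Gamma$ may move the base and there is no fibration on $M$. We recover the relation for the Pontryagin class from the invariance of the signature under bounded homotopy equivalences.

\

\noindent {\bf Notations.} $\PN_n = \PN(V)$ is the space of lines in $V = \KC^{n+1}$, and $h$ is the hyperplane class. An $a$--plane is a linear subspace $\PN_a$. Domains are connected. Hausdorff measures refer to the Fubini--Study metric.

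\section{Projective uniformization}

\subsection{Divisible domains}
We say that $\Gamma \subset PGl(V)$ {\em divides} the domain $\Omega = \PN_n \setminus E$ if it acts freely and properly discontinuously on $\Omega$ with compact quotient $M$. Then $\Gamma$ is discrete and finitely generated. By Selberg's lemma it has a torsion free subgroup of finite index. From now on $\Gamma$ is {\em torsion free} and divides $\Omega$, and $E \not= \emptyset$. In particular $\Gamma$ is infinite.

If $\sH^{2n-2}(E) = 0$, then $\PN_n \setminus E$ is connected and simply connected, and all its holomorphic automorphisms are projective (\cite{La}). For analytic $E$ the last statement follows from Hartogs' theorem. So the manifolds in Corollary~\ref{zar} and Theorem~\ref{thin} are of the above form, up to a finite \'etale covering.

We consider two assumptions:
\begin{itemize}
 \item[(S)] every component of $E$ is a complex submanifold,
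 \item[(H)] $n = 2a+1 \ge 3$ and $\sH^n(E) = 0$.
\end{itemize}
Either one implies that $\Omega$ is dense.

\subsection{Ends}
Since the action is cocompact, the ends of $\Omega$ are the ends of $\Gamma$ (\cite{Ho}). They can be read off from $E$:

\begin{lemma} \label{ends}
There is an equivariant bijection $e \mapsto Z_e$ from the ends of $\Gamma$ to the components of $E$ with the following property. Let $x_j$ stay in a compact subset of $\Omega$. Then $\gamma_j \in \Gamma$ converges to $e$ if and only if all accumulation points of $\gamma_jx_j$ lie in $Z_e$.
\end{lemma}

\begin{proof}
Exhaust $\Omega$ by compact connected domains $K_i$ with smooth boundary, each in the interior of the next. Let $U$ be a component of $\PN_n \setminus K_i$. Then $\partial U$ is connected. Otherwise a path through $U$ and back through $K_i$ would be a loop crossing a closed real hypersurface exactly once, but $\PN_n$ is simply connected. Every point of $U \cap \Omega$ can be joined inside $U \cap \Omega$ to a collar of $\partial U$. Hence $U \cap \Omega$ is connected.

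The ends of $\Omega$ therefore correspond to the decreasing sequences of components $U_i$ of $\PN_n \setminus K_i$. For such a sequence $\overline{U}_{i+1} \subset U_i$. So $\bigcap U_i$ is a component of $E$, and the $U_i$ form a basis of its neighborhoods. Every component arises from exactly one sequence.
\end{proof}

Recall that $\Gamma$ has one, two or infinitely many ends, and that it is virtually cyclic if it has two (\cite{Ho}). If it has infinitely many, then it is a free product $\Gamma_1 * \Gamma_2$ of non--trivial groups (\cite{St}). In this case no end is fixed by $\Gamma$. Indeed, each end is a limit of words beginning with a letter from one of the two factors, and a non--trivial element of the other factor moves it.

\subsection{Limit pairs}
The following use of the Cartan decomposition is familiar from the theory of Kleinian groups; compare \cite{Fr}, \cite{Ka2}, \cite{KLP}.

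\begin{definition}
A {\em limit pair} of a sequence of distinct elements $\gamma_j \in \Gamma$ is a pair $(A,R)$ of non--empty linear subspaces contained in $E$, with $\dim A + \dim R = n-1$, such that
\begin{equation} \label{dyn}
 \begin{array}{l}
 x_j \to x \notin R \quad \Longrightarrow \quad \gamma_jx_j \mbox{ accumulates only in } A, \\
 y_j \to y \notin A \quad \Longrightarrow \quad \gamma_j^{-1}y_j \mbox{ accumulates only in } R.
 \end{array}
\end{equation}
\end{definition}

In this situation $(R,A)$ is a limit pair of $\gamma_j^{-1}$, and $(A, \delta R)$ is one of $\gamma_j\delta^{-1}$ for any $\delta \in \Gamma$.

\begin{lemma} \label{pairs}
Assume (S) or (H).
\begin{enumerate}
 \item Every sequence of distinct elements of $\Gamma$ has a subsequence with a limit pair $(A,R)$. Under (H), both $A$ and $R$ are $a$--planes.
 \item For every $z \in E$ there is a limit pair $(A,R)$ with $z \in A$.
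\end{enumerate}
\end{lemma}

\begin{proof}
1.) Represent $\gamma_j$ by $k_jD_jl_j$, where $k_j$ and $l_j$ are unitary and $D_j$ is diagonal with positive non--increasing entries. We may assume that $k_j \to k$, that $l_j \to l$, and that the ratio of each diagonal entry to the preceding one converges. Cut the standard basis at the places where the limit is zero. This gives
\[V = V_1 \oplus \cdots \oplus V_m.\]
For $0 \le t \le m$ put $A_t = k\PN(V_{\le t})$ and $R_t = l^{-1}\PN(V_{>t})$. For $0 < t < m$ the pair $(A_t, R_t)$ has the right dimensions and satisfies (\ref{dyn}).

Let $t$ be minimal with $R_t \subset E$. Then $t \ge 1$, and $R_{t-1} \cap \Omega$ is open in $R_{t-1}$ and not empty. Its points have the form
\[x = l^{-1}[v+w], \quad 0 \not= v \in V_t, \quad w \in V_{>t}.\]
Scale $D_j$ so that its restriction to $V_t$ converges to an invertible map $D$. For any $u \in V_{<t}$ we have
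\[x_j = l_j^{-1}[D_j^{-1}u + v + w] \to x, \qquad \gamma_jx_j \to k[u + Dv].\]
As the action is properly discontinuous, $k[u+Dv] \in E$. These points fill a non--empty open subset $A'$ of $A_t$. In particular $t < m$, because $E$ has no interior points. It remains to show $A_t \subset E$.

Under (S), a connected open subset of $A'$ lies in one component of $E$. This component is analytic, so it contains $A_t$.

Under (H), $E$ is nowhere dense in every linear subspace of dimension greater than $a$. Hence $\dim A_t = \dim R_t = a$. For the same reason $R_{t-1} \cap \Omega$ is dense in $R_{t-1}$. Then $A'$ is dense in $A_t$, and $A_t \subset E$.

2.) As $\Omega$ is dense and $M$ is compact, $z = \lim \gamma_jx_j$ with distinct $\gamma_j$ and $x_j \to x \in \Omega$. Apply 1.) and note that $x \notin R$.
\end{proof}

\section{Nonlinear complements}
In this section $E = Z$ is a connected submanifold which is not a linear subspace. We use two results from projective geometry.

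{\em Zak's theorem on tangencies} (\cite{Za}, Chapter I). Let $Z \subset \PN_m$ be smooth, connected and not contained in a hyperplane, of codimension $c \ge 1$. Then a hyperplane is tangent to $Z$ along a set of dimension at most $c-1$.

{\em Sato's theorem} (\cite{Sa}, Main Theorem). Let $Z \subset \PN_n$ be smooth, connected and covered by $a$--planes, where $2a > \dim Z \ge 2$. Then $Z$ is a projective bundle over a smooth variety, and the fibers are linear subspaces of dimension at least $a$.

\begin{proposition} \label{nonlin}
$Z$ is the Segre variety $\PN_1 \times \PN_a \subset \PN_{2a+1}$ or a quadric in $\PN_7$.
\end{proposition}

\begin{proof}
Let $\PN_m$ be the linear span of $Z$, and let $c$ be the codimension of $Z$ in it. We first recall Zak's bound for a linear subspace $L \subset Z$ of dimension $\ell$. The pairs $(x,H)$, where $x \in L$ and $H \subset \PN_m$ is a hyperplane tangent to $Z$ at $x$, form a variety of dimension $\ell + c - 1$. All these hyperplanes contain $L$. Hence
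\[\ell + c - 1 \le (m - \ell - 1) + (c-1), \quad \mbox{i.e.,} \quad 2\ell \le m-1.\]
Apply this to both members of a limit pair. We find $m = n = 2a+1$, and both members are $a$--planes. By Lemma~\ref{pairs}, $Z$ is covered by $a$--planes.

Assume $c = 1$. A smooth hypersurface of degree at least three in $\PN_n$, $n \ge 3$, has only finitely many projective automorphisms (\cite{MM}). So $Z$ is a quadric. The preimage of $\Gamma$ in $O(n+1,\KC)$ acts properly discontinuously and cocompactly on the double covering $O(n+1,\KC)/O(n,\KC)$ of $\Omega$. By \cite{KMT}, Theorem 1.8, such a subgroup exists only for $n \in \{1,3,7\}$. The quadric in $\PN_3$ is a Segre variety.

Assume $c \ge 2$. Then $a < \dim Z < 2a$, and Sato's theorem gives a projective bundle $Z \lra C$. By the above bound its fibers are $a$--planes. Let $b = \dim C \ge 1$. On a fiber $L$ the sequence of normal bundles reads
\[0 \lra \sO_L^{\oplus b} \lra \sO_L(1)^{\oplus a+1} \lra N_{Z/\PN_n}|_L \lra 0.\]
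The last bundle has rank $a+1-b$ and $c_a = (a+1)h^a \not= 0$. Hence $C$ is a curve.

Write $Z = \PN(\sL)$, where $\sL \subset V \otimes \sO_C$ is a subbundle of rank $a+1$ and degree $-d$. On $C \times C$ consider the natural map
\[pr_1^*\sL \lra pr_2^*\big((V \otimes \sO_C)/\sL\big)\]
between bundles of rank $a+1$. It is an isomorphism away from the diagonal $\Delta$, since distinct fibers are disjoint. It vanishes on $\Delta$. Its derivative in the normal direction is an isomorphism, since $\PN(\sL) \lra \PN_n$ is an immersion. Taking determinants,
\[(a+1)\Delta \equiv d(F_1 + F_2),\]
where $F_1$, $F_2$ are fibers of the two projections. Intersection with $F_1$ gives $d = a+1$. Then $\Delta^2 = 2$, so $C \simeq \PN_1$. The bundle $\sL$ has no trivial summand, as the fibers have no common point. Therefore $\sL \simeq \sO(-1)^{\oplus a+1}$. The injective map $V^* \lra H^0(C, \sL^*)$ is bijective for reasons of dimension, and $Z$ is the Segre variety.
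\end{proof}

\begin{proposition} \label{lattice}
Let $Z = \PN_1 \times \PN_a$ with $a \ge 2$, so that $\Gamma \subset PGl_2(\KC) \times PGl_{a+1}(\KC)$. Then the first projection maps $\Gamma$ isomorphically onto a cocompact lattice.
\end{proposition}

\begin{proof}
Assume that $\gamma_j = (\alpha_j, \beta_j)$ are distinct and $\alpha_j \to \alpha \in PGl_2(\KC)$. A limit pair of a subsequence consists of $a$--planes in $Z$, say $A = \{p\} \times \PN_a$ and $R = \{p'\} \times \PN_a$. By (\ref{dyn}), $\alpha$ maps $\PN_1 \setminus \{p'\}$ to $p$, which is absurd. So the first projection has discrete image and finite, hence trivial, kernel.

If the image were not cocompact, $\Gamma$ would be the fundamental group of an open aspherical $3$--manifold, hence of cohomological dimension at most two. Now $\Omega$ consists of the tensors of rank two. It is a principal $PGl_2(\KC)$--bundle over the Grassmannian of two--dimensional subspaces of $\KC^{a+1}$. So it has the homotopy type of a manifold of real dimension $2n-3$. The spectral sequence of the covering $\Omega \lra M$ would give $H^{2n}(M,\KZ) = 0$, a contradiction.
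\end{proof}

\section{Linear complements}
In this section $E = \PN(W)$ for a subspace $W \subset V$ of dimension $g \ge 1$. Projection from $E$ gives
\[\pi: \Omega \lra P = \PN(V/W) \simeq \PN_r, \qquad r = n - g = {\rm codim}\, E - 1.\]
It identifies $\Omega$ with the total space of $\sO_P(1)^{\oplus g}$. The group $\Gamma$ acts on $P$, the map $\pi$ is equivariant, and $\Gamma$ maps fibers to fibers by affine transformations.

\begin{proposition} \label{lin}
In the above situation, either $r = 0$, or $r = 1$ and $n$ is odd.
\end{proposition}

Before the proof we state the topological result needed, and we compare the fibers of $\pi$. A comparison of fibers is also behind the obstruction in \cite{KMT} for reductive homogeneous spaces. That obstruction concerns the fiber homotopy type of a sphere bundle, which does not determine Pontryagin classes. We reach these by keeping control over a symmetric space. This device comes from work on the Novikov conjecture (\cite{Kas}, \cite{FW}; see \cite{Dr} for the passage to Euclidean space).

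\subsection{Bounded homotopy equivalences}
Let $X'$ be a connected oriented smooth manifold of real dimension $m+4$, and let $p: X' \lra \KR^m$ be smooth and proper. The regular fibers of $p$ are closed oriented $4$--manifolds, all of the same signature ${\rm sign}(p)$. Let $X$ be a second connected oriented manifold of the same dimension. A smooth map $f: X \lra X'$ is a {\em bounded homotopy equivalence over $\KR^m$} if $pf$ is proper and if there are a map $f': X' \lra X$ and homotopies $f'f \simeq id$, $ff' \simeq id$ with the following property: the images of their tracks under $pf$ and $p$, respectively, have uniformly bounded diameter.

The next theorem is the bounded form of Novikov's argument for the topological invariance of rational Pontryagin classes (\cite{Ra}, \cite{FP}, \cite{PRW}).

\begin{theorem} \label{nov}
If $f$ is a bounded homotopy equivalence over $\KR^m$, then ${\rm sign}(pf) = \pm\, {\rm sign}(p)$, the sign being the degree of $f$.
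\end{theorem}

\subsection{Transport between the fibers}
Let $B = PGl(V)/PU(V)$. This is a complete simply connected Riemannian manifold of non--positive curvature, on which $\Gamma$ acts freely and properly discontinuously by isometries. Let $S$ be the set of $r$--planes contained in $\Omega$. It is an affine space, and each of its members is a section of $\pi$. Since $B$ and $S$ are contractible, there are smooth $\Gamma$--equivariant maps
\[\varphi: \Omega \lra B, \qquad s: B \lra S.\]
They are sections of the associated bundles over $\Omega/\Gamma$ and $B/\Gamma$. The map $\varphi$ is proper, because $M$ is compact.

For $z \in B$ and $b \in P$ let $\sigma(z,b) \in \Omega$ be the point of $s(z)$ over $b$. For $x \in \Omega$ and $t \in [0,1]$ put
\[T(x,b) = \sigma(\varphi(x), b), \qquad G_t(x,b) = (1-t)\,x + t\, T\big(T(x,b), \pi(x)\big).\]
Thus $T$ carries $x$ to the fiber over $b$. The convex combination is taken in the affine space $\pi^{-1}(\pi(x))$. All these maps are equivariant.

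\begin{lemma} \label{bounds}
\begin{enumerate}
 \item There is a constant $C$ such that $\varphi(T(x,b))$ and $\varphi(G_t(x,b))$ have distance at most $C$ from $\varphi(x)$, for all $x$, $b$, $t$.
 \item For every $\rho > 0$ there is a constant $C_\rho$ such that $\dist(z, \varphi(x)) \le \rho$ implies $\dist(z, \varphi(\sigma(z,b))) \le C_\rho$ for all $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The distances in question are continuous $\Gamma$--invariant functions on $\Omega \times P \times [0,1]$ and on $\{(x,z,b) \mid \dist(z,\varphi(x)) \le \rho\}$, respectively. Both spaces map properly and equivariantly to $\Omega$. So their quotients by $\Gamma$ are compact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}]
Assume $r \ge 1$ and put $k = \min(r,2)$. Choose a $k$--plane $P' \subset P$ and a point $o \in P'$. Neither needs to be invariant under $\Gamma$. Let
\[N = \pi^{-1}(P'), \qquad F = \pi^{-1}(o) \simeq \KR^{2g}, \qquad \tau = T(\,\cdot\,, o): N \lra F.\]
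By Lemma~\ref{bounds} and the properness of $\varphi$, the map $\tau$ is proper. Put $q = \tau \circ \tau: N \lra F$. For the same reason $G_t(\,\cdot\,,o)$ is a proper homotopy from $id_F$ to $q|_F$. Hence $q|_F$ has degree $1$ and $\tau|_F$ has degree $\pm 1$.

Let $y_0 \in F$ be a regular value of both $q$ and $\tau|_F$. Then
\[Y = q^{-1}(y_0)\]
is a closed oriented manifold of real dimension $2k$ with trivial normal bundle in $N$. The proper map $(\pi, q): N \lra P' \times F$ commutes with the projections to $P'$ and has degree one on the fiber over $o$. So it has degree one, and $\pi: Y \lra P'$ has degree $\pm 1$. By the Euler sequence, $T_N$ is stably isomorphic to $\pi^*\sO(1)^{\oplus k+1+g}$ as a smooth complex bundle. Therefore
\begin{equation} \label{classes}
 w_2(Y) \equiv (k+1+g)\,\pi^*h \bmod 2, \qquad p_1(Y) = (k+1+g)\,\pi^*h^2.
\end{equation}

If $r = 1$, then $Y$ is an oriented surface and $w_2(Y) = 0$. So $g + 2 = n+1$ is even.

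Let $r \ge 2$. By (\ref{classes}) and the signature theorem,
\begin{equation} \label{sigY}
 |{\rm sign}(Y)| = \frac{3+g}{3} > 1.
\end{equation}
We will compute this signature a second time. Let $\nu = \dim B$ and $m = \nu + 2g$. Trivialize the tangent bundle of $B$ by an orthonormal frame and put
\[\lambda(z,z') = \exp_z^{-1}(z') \in \KR^\nu.\]
Then $|\lambda(z,z')| = \dist(z,z')$. As the curvature is non--positive,
\begin{equation} \label{lip}
 |\lambda(z,z') - \lambda(z,z'')| \le \dist(z',z'').
\end{equation}
Define
\[p: P' \times F \times B \lra \KR^\nu \times F = \KR^m, \qquad p(b,y,z) = \big(\lambda(z,\varphi(y)),\, \sigma(z,o)\big).\]

We claim that $p$ is proper. Let $p(b,y,z)$ stay in a compact set. Then $\dist(z,\varphi(y))$ is bounded, and $\varphi(\sigma(z,o))$ stays in a compact subset of $B$. By Lemma~\ref{bounds}, 2.), $z$ is bounded. Then $\varphi(y)$ is bounded, and so is $y$.

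Next consider the maps
\[\begin{array}{ll}
 f: N \times B \lra P' \times F \times B, & f(x,z) = (\pi(x), \tau(x), z), \\
 f': P' \times F \times B \lra N \times B, & f'(b,y,z) = (T(y,b), z).
\end{array}\]
Both manifolds have dimension $m+4$, and $f$ is proper. The homotopies
\[(x,z) \mapsto (G_t(x,o), z), \qquad (b,y,z) \mapsto (b, G_t(y,b), z)\]
join the identities to $f'f$ and $ff'$. They do not move $z$. So the second components of $pf$ and $p$ are constant along their tracks. By Lemma~\ref{bounds}, 1.), the point $\varphi(\tau(G_t(x,o)))$ stays within $2C$ of $\varphi(x)$, and $\varphi(G_t(y,b))$ stays within $C$ of $\varphi(y)$. By (\ref{lip}) the first components vary by at most $4C$ along each track. Thus $f$ is a bounded homotopy equivalence over $\KR^m$.

Finally we determine the fibers over $(0,y_0)$. The first component of $p$ vanishes exactly on the graph $\{z = \varphi(y)\} \simeq P' \times F$. It vanishes transversally, because the derivative of $\lambda(z,z')$ with respect to $z$ at $z = z'$ is $-id$. On this graph the second component equals $\tau(y)$. In the same way, the first component of $pf$ vanishes transversally on $\{z = \varphi(\tau(x))\} \simeq N$, and there the second component equals $q(x)$. Hence $(0,y_0)$ is a regular value of both maps, and
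\[p^{-1}(0,y_0) \simeq \PN_2 \times (\tau|_F)^{-1}(y_0), \qquad (pf)^{-1}(0,y_0) \simeq Y.\]
The first manifold has signature $\pm\deg(\tau|_F) = \pm 1$. Theorem~\ref{nov} gives ${\rm sign}(Y) = \pm 1$, contradicting (\ref{sigY}).
\end{proof}

\section{Disconnected complements} \label{disc}

\begin{proposition} \label{comp}
Assume (S), and assume that $E$ is not connected. Then $E$ is as in 5.) or 6.) of Theorem~\ref{main}.
\end{proposition}

\begin{proof}
The dimensions of two disjoint subvarieties of $\PN_n$ add up to at most $n-1$. So if the members of a limit pair lie in different components of $E$, then they are equal to these components.

We claim that every component $Z$ is the first member of such a pair. By Lemma~\ref{pairs} there is a limit pair $(A,R)$ with $A \subset Z$. If $R \not\subset Z$ we are done. If $R \subset Z$ and $\delta Z \not= Z$ for some $\delta \in \Gamma$, we take $(A, \delta R)$. If $Z$ is invariant under $\Gamma$, choose a limit pair $(A',R')$ with $A'$ in another component. Then (\ref{dyn}) forces $Z \subset R'$, and we take $(R',A')$.

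Thus all components are linear. If there are exactly two, we are in case 5.). Otherwise there are infinitely many, and none is invariant under $\Gamma$, by Lemma~\ref{ends} and the remarks following it. Let $Z$ be a component of minimal dimension, and let $(Z,Z')$ be a limit pair of $\gamma_j$ as above. For any component $Y \not= Z'$, every limit of the linear spaces $\gamma_jY$ lies in $Z$. So $\dim Y = \dim Z$. If $\dim Z'$ were larger, $Z'$ would be invariant. Hence all components have the same dimension $a$, and $2a = n-1$.
\end{proof}

\begin{proposition} \label{free}
Let $n = 2a+1 \ge 5$, and assume that all components of $E$ are $a$--planes. Then $\Gamma$ is free.
\end{proposition}

\begin{proof}
Assume not. Since $\Gamma$ is finitely generated and torsion free, the theorems of Grushko and Stallings (\cite{St}) give $\Gamma = \Gamma_1 * \Gamma_2$, where $\Gamma_1$ has one end and $\Gamma_2$ may be trivial. Form the Cayley graph with respect to a union of finite generating sets of the factors. The end of $\Gamma_1$ determines an end $e$ of $\Gamma$ fixed by $\Gamma_1$. Let $Z = Z_e$. We show that $\Gamma_1$ divides $\PN_n \setminus Z$. This contradicts Proposition~\ref{lin}, as $Z$ has codimension $a+1 \ge 3$.

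Let $\gamma_j \in \Gamma_1$ be a sequence with limit pair $(A,R)$. Both $\gamma_j$ and $\gamma_j^{-1}$ converge to $e$. By Lemma~\ref{ends}, $A$ and $R$ meet $Z$, so $A = R = Z$. By (\ref{dyn}) and Lemma~\ref{pairs}, the action of $\Gamma_1$ on $\PN_n \setminus Z$ is properly discontinuous. It is free because $\Gamma_1$ is torsion free.

Let $\Sigma \subset \Gamma$ consist of $1$ and of the reduced words beginning with a letter from $\Gamma_2$. Then $\Gamma = \Gamma_1\Sigma$. The vertex $1$ separates $\Sigma \setminus \{1\}$ from $\Gamma_1 \setminus \{1\}$, so no sequence in $\Sigma$ converges to $e$. Choose a compact set $K_0 \subset \Omega$ with $\Gamma K_0 = \Omega$, and let $K$ be the closure of $\Sigma K_0$ in $\PN_n$. By Lemma~\ref{ends}, $K$ does not meet $Z$. Then $\Gamma_1K$ is closed in $\PN_n \setminus Z$ and contains the dense set $\Omega$. Hence the action is cocompact.
\end{proof}

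\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{zar}]
Pass to a torsion free subgroup of finite index. If $E$ is connected and linear, Proposition~\ref{lin} gives 1.) or 2.). If it is connected and not linear, Proposition~\ref{nonlin} gives 3.) or 4.). Otherwise Proposition~\ref{comp} gives 5.) or 6.). In case 5.) the group has two ends by Lemma~\ref{ends}, so it is virtually cyclic. In case 6.) Proposition~\ref{free} applies.

In the Corollary the deck transformations are projective, there are finitely many components, and hypersurfaces are excluded. This leaves 2.), 5.), and 3.) with $a \ge 2$. The last assertion is Proposition~\ref{lattice}. Existence is shown in section~\ref{Ex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thin}]
We may assume $E \not= \emptyset$ and $\Gamma$ torsion free. Then (H) holds. By Proposition~\ref{free} it suffices to show that every component of $E$ is an $a$--plane.

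First, $\Omega$ contains an $a$--plane $L$. Indeed, assume that it contains an $(i-1)$--plane with $1 \le i \le a$, and project from this plane to $\PN_{n-i}$. The projection is Lipschitz on $E$, and $2(n-i) > n$. So the image of $E$ misses a point, and $\Omega$ contains an $i$--plane.

If $(A,R)$ is a limit pair of $\gamma_j$, then $\gamma_j\delta L \to A$ in the Grassmannian for every $\delta \in \Gamma$, because $\delta L$ does not meet $R$. Together with Lemma~\ref{pairs} this has two consequences. Every limit of planes $\gamma L$ with $\gamma \to \infty$ lies in $E$. And for fixed $\delta$, the distance between $\gamma L$ and $\gamma\delta L$ tends to zero as $\gamma \to \infty$.

Suppose that a component $Z_e$ is not an $a$--plane. By Lemma~\ref{pairs} it contains two distinct planes $A = \lim \gamma_jL$ and $A' = \lim \gamma_j'L$. By Lemma~\ref{ends} both sequences converge to $e$. So we can join $\gamma_j$ to $\gamma_j'$ by paths in the Cayley graph which eventually avoid every finite set. The translates of $L$ along these paths form chains in the Grassmannian whose steps tend to zero. A Hausdorff limit of the chains is a compact connected family of $a$--planes in $E$ containing $A$ and $A'$.

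Let $\pi: \PN_n \setminus L \lra \PN_a$ be the projection from $L$. All planes of the family are sections of $\pi$. For $b$ outside a proper linear subspace of $\PN_a$, the sections $A$ and $A'$ differ at $b$. Then $E \cap \pi^{-1}(b)$ contains a connected set with more than one point, so it has positive $\sH^1$--measure. But $\pi$ is Lipschitz on $E$, and Eilenberg's inequality (\cite{Fe}, 2.10.25) says
\[\int^*_{\PN_a} \sH^1(E \cap \pi^{-1}(b))\, d\sH^{2a}(b) \le {\rm const} \cdot \sH^{2a+1}(E) = 0.\]
This is a contradiction.
\end{proof}

\section{Examples} \label{Ex}
None of the following constructions is new. We collect them to show that no case of Theorem~\ref{main} can be omitted and that Theorem~\ref{thin} is sharp.

\subsection{Linear subspaces}
Complex tori give case 1.). For case 5.) write $V = V' \oplus V''$. The cyclic group generated by $(v',v'') \mapsto (2v',v'')$ divides the complement of $\PN(V') \cup \PN(V'')$.

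\begin{example} (Blanchard manifolds; \cite{Bl}, \cite{So})
Let $n$ be odd and $V = \KC^2 \oplus W$. As $\dim W = n-1$ is even, there is an antilinear map $J$ of $W$ with $J^2 = -1$. Let $w \in W$ act on $V$ by
\[(u_1,u_2,v) \mapsto (u_1,u_2,\, v + u_1w + u_2Jw).\]
For $w \not= 0$ the vectors $w$ and $Jw$ are linearly independent over $\KC$. Hence the real vector group $W$ acts simply transitively on the fibers of $\PN_n \setminus \PN(W) \lra \PN_1$. Any lattice in $W$ divides this domain. This is case 2.). For $n = 3$ the complement is a line and the group is $\KZ^4$.
\end{example}

\subsection{From hyperbolic manifolds}
Let $V$ be the space of complex $2 \times (a+1)$ matrices, $a \ge 1$, with $PGl_2(\KC)$ acting on $\PN(V) = \PN_{2a+1}$ from the left. The non--zero positive semidefinite hermitian $2 \times 2$ matrices, up to positive scalars, form the closure $\overline{H} = H \cup \PN_1$ of hyperbolic $3$--space $H$. The map
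\[\mu: \PN_{2a+1} \lra \overline{H}, \qquad [X] \mapsto [X\overline{X}^t],\]
is continuous, proper and equivariant. The preimage of the boundary is the Segre variety $\PN_1 \times \PN_a$, on which $\mu$ is the first projection.

Let $\Gamma \subset PGl_2(\KC)$ be torsion free and convex cocompact with limit set $\Lambda$. It acts freely, properly discontinuously and cocompactly on $\overline{H} \setminus \Lambda$. Therefore it divides the complement of
\[E = \mu^{-1}(\Lambda) = \Lambda \times \PN_a.\]

\begin{example}
1.) For a cocompact lattice, $\Lambda = \PN_1$. This is case 3.).

2.) For a Schottky group of rank at least two, $\Lambda$ is a Cantor set. This is case 6.); see \cite{No}, \cite{SV} for more general Schottky groups.

3.) For a cocompact Fuchsian group, $\Lambda$ is a circle. Then $E$ is a real submanifold of dimension $n = 2a+1$, so $\sH^n(E) < \infty$. The group is a surface group and is not virtually free.
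\end{example}

\subsection{The quadric in $\PN_7$}
The subgroup $Spin(1,7)$ of $O(8,\KC)$ acts transitively with compact stabilizer on $O(8,\KC)/O(7,\KC)$ (\cite{KY}, Theorem 4.2.1). A torsion free cocompact lattice in its image in $PGl_8(\KC)$ divides the complement of the quadric. This is case 4.).

\begin{thebibliography}{PRW}

\bibitem[Bl]{Bl} A. Blanchard, Sur les vari\'et\'es analytiques complexes. Ann. Sci. \'Ecole Norm. Sup. 73 (1956), 157--202.

\bibitem[CS]{CS} A. Cano, J. Seade, On discrete groups of automorphisms of $\PN^2_{\KC}$. Geom. Dedicata 168 (2014), 9--60.

\bibitem[CHK]{CHK} B. Claudon, A. H\"oring, J. Koll\'ar, Algebraic varieties with quasi-projective universal cover. J. Reine Angew. Math. 679 (2013), 207--221; arXiv:1102.2762.

\bibitem[Dr]{Dr} A. Dranishnikov, On hypereuclidean manifolds. Geom. Dedicata 117 (2006), 215--231.

\bibitem[Fe]{Fe} H. Federer, Geometric measure theory. Springer, 1969.

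\bibitem[FP]{FP} S. Ferry, E. K. Pedersen, Epsilon surgery theory. In: Novikov conjectures, index theorems and rigidity, Vol. 2. London Math. Soc. Lecture Notes 227 (1995).

\bibitem[FW]{FW} S. Ferry, S. Weinberger, Curvature, tangentiality, and controlled topology. Invent. Math. 105 (1991), 401--414.

\bibitem[Fr]{Fr} C. Frances, Lorentzian Kleinian groups. Comment. Math. Helv. 80 (2005), 883--910.

\bibitem[Ho]{Ho} H. Hopf, Enden offener R\"aume und unendliche diskontinuierliche Gruppen. Comment. Math. Helv. 16 (1944), 81--100.

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, Dynamics on flag manifolds: domains of proper discontinuity and cocompactness. Geom. Topol. 22 (2018), 157--234.

\bibitem[Kas]{Kas} G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture. Invent. Math. 91 (1988), 147--201.

\bibitem[KMT]{KMT} F. Kassel, Y. Morita, N. Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles. arXiv:2601.05857.

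\bibitem[Ka1]{Ka1} M. Kato, Factorization of compact complex 3-folds which admit certain projective structures. Tohoku Math. J. 41 (1989), 359--397.

\bibitem[Ka2]{Ka2} M. Kato, Compact quotients with positive algebraic dimensions of large domains in a complex projective 3-space. J. Math. Soc. Japan 62 (2010), 1317--1371.

\bibitem[Ka3]{Ka3} M. Kato, On odd dimensional complex analytic Kleinian groups. arXiv:1707.09104.

\bibitem[Kl]{Kl} B. Klingler, Structures affines et projectives sur les surfaces complexes. Ann. Inst. Fourier 48 (1998), 441--477.

\bibitem[KO]{KO} S. Kobayashi, T. Ochiai, Holomorphic projective structures on compact complex surfaces. Math. Ann. 249 (1980), 75--94.

\bibitem[KY]{KY} T. Kobayashi, T. Yoshino, Compact Clifford--Klein forms of symmetric spaces -- revisited. Pure Appl. Math. Q. 1 (2005), 591--663.

\bibitem[La]{La} F. L\'arusson, Compact quotients of large domains in complex projective space. Ann. Inst. Fourier 48 (1998), 223--246.

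\bibitem[MM]{MM} H. Matsumura, P. Monsky, On the automorphisms of hypersurfaces. J. Math. Kyoto Univ. 3 (1964), 347--361.

\bibitem[No]{No} M. V. Nori, The Schottky groups in higher dimensions. Contemp. Math. 58, Part I (1986), 195--197.

\bibitem[PRW]{PRW} E. K. Pedersen, J. Roe, S. Weinberger, On the homotopy invariance of the boundedly controlled analytic signature of a manifold over an open cone. In: Novikov conjectures, index theorems and rigidity, Vol. 2. London Math. Soc. Lecture Notes 227 (1995).

\bibitem[Ra]{Ra} A. Ranicki, On the Novikov conjecture. In: Novikov conjectures, index theorems and rigidity, Vol. 1. London Math. Soc. Lecture Notes 226 (1995).

\bibitem[Sa]{Sa} E. Sato, Projective manifolds swept out by large dimensional linear spaces. Tohoku Math. J. 49 (1997), 299--321.

\bibitem[SV]{SV} J. Seade, A. Verjovsky, Complex Schottky groups. Ast\'erisque 287 (2003), 251--272.

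\bibitem[So]{So} A. J. Sommese, Quaternionic manifolds. Math. Ann. 212 (1975), 191--214.

\bibitem[St]{St} J. Stallings, On torsion-free groups with infinitely many ends. Ann. of Math. 88 (1968), 312--334.

\bibitem[Za]{Za} F. L. Zak, Tangents and secants of algebraic varieties. Transl. Math. Monographs 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
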